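\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amsmath,amssymb}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Integrality at ordinary points]{Integrality at ordinary points of hypergeometric equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The Andr\'e-Christol conjecture predicts that a transcendental solution of a linear differential equation cannot have almost integral Taylor coefficients at an ordinary point. We prove that at any given algebraic point it holds, in the strong form proposed by Lam and Litt, for all but finitely many hypergeometric equations of Calabi-Yau type. For the Dwork family of degree $N$ it holds at every nonzero parameter of logarithmic height at most $N-\log N-4$.
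\end{abstract}
\maketitle

\section{Introduction}

Dwork's formulas for unit roots of zeta functions \cite{D} start from a solution of a Picard-Fuchs equation with $p$-integral coefficients. The criteria of Christol \cite{C} and of Adolphson and Sperber \cite{AS} supply many transcendental hypergeometric series that serve this purpose for almost all $p$ at once. All of them are expansions at a singular point, and it is expected that this is unavoidable. The Andr\'e-Christol conjecture \cite[Remarque~5.3.2]{A} asserts that a solution of a linear differential equation over $\overline{\mathbb Q}(t)$ is algebraic if its Taylor coefficients at an ordinary point are $p$-integral for almost all $p$. Lam and Litt \cite{LL} conjecture that it suffices for the first $\omega(p)$ coefficients to be $p$-integral, where $\omega(p)/p\to\infty$. In this form the conjecture implies the Grothendieck-Katz conjecture.

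These conjectures are open even for hypergeometric equations. Katz's theorem on $p$-curvature \cite{K} requires a full basis of solutions, whereas here only one solution is given, and its initial conditions are arbitrary. Lam and Litt proved their conjecture for Picard-Fuchs equations when the initial condition is a cycle class. They also proved the Andr\'e-Christol conjecture for symmetric powers of the equation of a family of elliptic curves. Ren \cite{R} treats families of K3 surfaces with initial condition in the Hodge line.

In this article we consider the equation satisfied by ${}_nF_{n-1}(\alpha_1,\dots,\alpha_n;1,\dots,1;t)$, with no restriction on the initial conditions. We prove both conjectures at all algebraic points whose height is less than an explicit number $H(\alpha)$ (Theorem~\ref{main}). For equations of Calabi-Yau type, $H(\alpha)$ grows at least linearly with $n$, so at a given point only finitely many of these equations are left undecided. For the Dwork family it grows like $n^2$. We do not obtain the conjectures at all points of a fixed equation. For the quintic family, for example, points of large height remain out of reach.

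As in \cite{AS}, we work with a whole class of contiguous series at once. We choose operators of degree $l$ in $t^{-1}$ that carry the holomorphic solution at the origin to a contiguous series vanishing there to order proportional to $nl$. The same operators carry an integral solution at an ordinary point to a series whose initial values are divisible by many primes, and this contradicts the product formula. The operators are Hermite-Pad\'e approximations of a classical kind, see \cite{N}. The extraction of prime factors from such approximations follows Chudnovsky \cite{Ch} and Hata~\cite{H}, and the description of contiguous solutions by rational functions is the Mellin transform point of view of Loeser and Sabbah \cite{LS}. The new step is the passage of divisibility to solutions at an ordinary point (Proposition~\ref{divisible}).

Section 2 contains the statements. In Section 3 we attach contiguous solutions to rational functions. In Section 4 we choose the rational functions and bound the resulting solutions at every place. Section 5 establishes the divisibility, and Section~6 completes the proof of the main theorem. Section 7 treats equations of Calabi-Yau type and the Dwork family. Apart from standard facts about heights and the digamma function, the proofs use only the prime number theorem for arithmetic progressions.

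{\bf Notation.} We write $(x)_m=x(x+1)\cdots(x+m-1)$ and $\vartheta=t\,d/dt$. The fractional part of a real number $u$ is $\{u\}$. For a statement $P$, the symbol $\chi(P)$ equals $1$ if $P$ is true and $0$ otherwise. If $v$ is a place of a number field $K$, then $\lvert\cdot\rvert_v$ extends the usual real or $p$-adic absolute value, and $d_v=[K_v:{\mathbb Q}_v]/[K:{\mathbb Q}]$. The height of $s\in K^\times$ is
\[ \hgt(s)=\sum_v d_v\log\max\{1,\lvert s\rvert_v\}=\hgt(s^{-1}). \]
An element of $K$ is {\it $p$-integral\/} if it is integral at every place above $p$.

\section{Statement of results}

Let $n\geq 3$ and let $\alpha=(\alpha_1,\dots,\alpha_n)$ be a sequence of rational numbers in the open interval $(0,1)$, with least common denominator $D$. We study the equation
\begin{equation}\label{ode}
\vartheta^n y=t(\vartheta+\alpha_1)\cdots(\vartheta+\alpha_n)y.
\end{equation}
Its singular points are $0$, $1$, and $\infty$. At the origin it has the solution
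\[ F(t)=\sum_{j=0}^\infty\frac{(\alpha_1)_j\cdots(\alpha_n)_j}{j!^n}\,t^j, \]
whose coefficients are $p$-integral for all $p\nmid D$.

For $h\in({\mathbb Z}/D{\mathbb Z})^\times$ put
\[ \alpha_i^{(h)}=\{h\alpha_i\},\qquad \delta_h=\min_i\alpha_i^{(h)}. \]
We denote the average over $h$ by angle brackets. For $0<x<1$ define
\begin{equation}\label{G}
G(x)=\int_0^\infty\chi(\{u\}>x)\,\frac{du}{u^2}=\sum_{i=0}^\infty\bigg(\frac{1}{i+x}-\frac{1}{i+1}\bigg).
\end{equation}
Thus $G(x)=\Gamma'(1)-\Gamma'(x)/\Gamma(x)$. If $D>2$ we set
\begin{equation}\label{H1}
H(\alpha)=(n-1)\big(\langle G(\delta_h)\rangle-\log 2\big)-\sum_{i=1}^n\big\langle G(\alpha_i^{(h)})\big\rangle-\log(en).
\end{equation}
If $D=2$, so that every $\alpha_i$ equals $1/2$, we set
\begin{equation}\label{H2}
H(\alpha)=(n-2)\Big(\frac{\pi}{4}-\frac{\log 2}{2}\Big)-2\log\frac{en}{2}.
\end{equation}

Our main result is the following.
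\begin{theorem}\label{main}
Let $K$ be a number field and let $s\in K\setminus\{0,1\}$ satisfy $\hgt(s)<H(\alpha)$. Let
\[ y=\sum_{i=0}^\infty y_i(t-s)^i\in K[[t-s]] \]
be a nonzero solution of \eqref{ode}. Then there is a constant $C$ such that the set of primes
\[ \{p\mid \text{$y_i$ is not $p$-integral for some $i\leq Cp$}\} \]
has positive lower density.
\end{theorem}

In particular, no nonzero solution at $s$ with coefficients in a number field satisfies the integrality hypothesis of Andr\'e and Christol or that of Lam and Litt. Both conjectures therefore hold for these solutions.

We say that \eqref{ode} is of {\it Calabi-Yau type\/} if $(\alpha_1^{(h)},\dots,\alpha_n^{(h)})$ is a permutation of $\alpha$ for every $h$. This is the case in which, after $t$ is rescaled, the coefficients of $F$ are ratios of factorials.

\begin{corollary}\label{CY}
Suppose that \eqref{ode} is of Calabi-Yau type, and let $N$ be the largest denominator of the $\alpha_i$. Then
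\[ H(\alpha)\geq N\Big(\frac{n}{15}-1\Big)-2\log(en). \]
Hence for each algebraic number $s\neq 0,1$, the conclusion of Theorem~\ref{main} holds for all but finitely many equations of Calabi-Yau type, of all orders $n\geq 3$ taken together.
\end{corollary}

The Dwork family of degree $N\geq 4$ is
\[ x_1^N+\cdots+x_N^N=N\psi\,x_1\cdots x_N. \]
The Picard-Fuchs equation of its holomorphic form, suitably normalized, is \eqref{ode} with $t=\psi^{-N}$ and $\alpha=(1/N,\dots,(N-1)/N)$, see \cite{K2}.

\begin{corollary}\label{Dwork}
Let $\psi_0$ be an algebraic number with $\psi_0^N\neq 0,1$ and
\[ \hgt(\psi_0)\leq N-\log N-4. \]
Then the conclusion of Theorem~\ref{main} holds for every nonzero solution of this Picard-Fuchs equation in powers of $\psi-\psi_0$ with coefficients in a number field.
\end{corollary}

\section{Contiguous solutions}

In this section $K$ is any field of characteristic zero, $s\in K\setminus\{0,1\}$, and $y\in K[[t-s]]$ is a nonzero solution of \eqref{ode}. Put
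\[ A(x)=(x+\alpha_1)\cdots(x+\alpha_n),\qquad B(x)=(x+1)^n. \]
For any polynomial $Q$ one has $Q(\vartheta+m)\circ t^{-m}=t^{-m}Q(\vartheta)$. Equation \eqref{ode} therefore gives, for all $m\in{\mathbb Z}$,
\begin{equation}\label{shifted}
B(\vartheta+m)(t^{-m-1}y)=A(\vartheta+m)(t^{-m}y).
\end{equation}
Define rational functions $\rho_m(x)$, $m\in{\mathbb Z}$, by $\rho_0=1$ and
\begin{equation}\label{rho}
B(x+m)\rho_{m+1}(x)=A(x+m)\rho_m(x).
\end{equation}
They satisfy
\begin{equation}\label{cocycle}
\rho_{m+m'}(x)=\rho_m(x)\rho_{m'}(x+m),\qquad \rho_m(x)=\frac{\prod_{i=1}^n(x+\alpha_i)_m}{(x+1)_m^n}\quad\text{for $m\geq 0$}.
\end{equation}
Let ${\mathcal M}_K=\sum_{m\in{\mathbb Z}}K[x]\rho_m\subseteq K(x)$. No $\alpha_i$ is an integer, so the numerator and denominator in \eqref{cocycle} are relatively prime. Thus
\begin{equation}\label{contains}
(x+1)_m^{-n}\in K[x]+K[x]\rho_m\subseteq{\mathcal M}_K\quad\text{for $m\geq 0$.}
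\end{equation}

\begin{lemma}\label{star}
There is a unique additive map ${\mathcal M}_K\to K[[t-s]]$, written $R\mapsto R*y$, such that $(Q\rho_m)*y=Q(\vartheta)(t^{-m}y)$ for all $Q\in K[x]$ and $m\in{\mathbb Z}$. It satisfies $(QR)*y=Q(\vartheta)(R*y)$ and
\begin{equation}\label{shift}
\big(R(x+m)\rho_m(x)\big)*y=t^{-m}(R*y).
\end{equation}
\end{lemma}

\begin{proof}
Let $\widetilde{\mathcal M}$ be the $K[x]$-module with generators $\tilde\rho_m$ and relations \eqref{rho}. By \eqref{shifted} it maps to $K[[t-s]]$, with $x$ acting as $\vartheta$ and $\tilde\rho_m\mapsto t^{-m}y$. We must show that the surjection $\widetilde{\mathcal M}\to{\mathcal M}_K$ is injective.

Localize at a maximal ideal of $K[x]$. Since no $\alpha_i$ is an integer, either all $A(x+m)$ or all $B(x+m)$ become units. In both cases each element of the localization of $\widetilde{\mathcal M}$ is a multiple of a single $\tilde\rho_m$. Injectivity follows because $\rho_m\neq 0$. Finally, \eqref{shift} follows from \eqref{cocycle} when $R=Q\rho_{m'}$, and hence holds in general.
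\end{proof}

By uniqueness, $R*y$ does not change when $K$ is enlarged.

\begin{lemma}\label{nonzero}
If $R\in{\mathcal M}_K$ is nonzero, then $R*y\neq 0$.
\end{lemma}

\begin{proof}
We may assume $K$ algebraically closed. If $R*y=0$, then $Q(\vartheta)y=0$, where $Q$ is the numerator of $R$. So $y$ is a finite sum of generalized eigenvectors $y^{(\gamma)}$ of $\vartheta$ with distinct eigenvalues $\gamma$. Multiplication by $t$ raises eigenvalues by $1$, so \eqref{ode} gives $\vartheta^ny^{(\gamma+1)}=tA(\vartheta)y^{(\gamma)}$ for all $\gamma$.

Consider a class modulo ${\mathbb Z}$ containing some $\gamma$ with $y^{(\gamma)}\neq 0$. The smallest such $\gamma$ in the class has $\vartheta^ny^{(\gamma)}=0$, so it equals $0$. The largest has $A(\vartheta)y^{(\gamma)}=0$, so it equals some $-\alpha_i$. This is impossible because $\alpha_i\notin{\mathbb Z}$.
\end{proof}

\begin{lemma}\label{equation}
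Let $R\in{\mathcal M}_K$ be nonzero and put $f=R*y$. Suppose that
\[ R(x+1)\rho_1(x)/R(x)=\tilde A(x)/\tilde B(x), \]
where $\tilde A$ and $\tilde B$ are monic polynomials of degree $d$ over a subring $\Lambda$ of $K$. Then every $\vartheta^af$ is a linear combination of $f,\vartheta f,\dots,\vartheta^{d-1}f$ with coefficients in $\Lambda[t,(1-t)^{-1}]$.
\end{lemma}

\begin{proof}
By \eqref{shift} we have $\tilde B(\vartheta)(t^{-1}f)=\tilde A(\vartheta)f$, that is, $\tilde B(\vartheta-1)f=t\tilde A(\vartheta)f$. The coefficient of $\vartheta^df$ in this equation is $1-t$. The ring $\Lambda[t,(1-t)^{-1}]$ is stable under $\vartheta$, so the assertion follows by induction on $a$.
\end{proof}

\section{Some auxiliary rational functions}

From now on $K$, $s$, and $y$ are as in Theorem~\ref{main}. Let $l$ be a positive even integer and set
\[ (r,k,k')=\begin{cases}\big(n-1,\ (n-1)l,\ 0\big)&\text{if $D>2$,}\\ \big(n-2,\ (n-2)l/2,\ (n-2)l/2\big)&\text{if $D=2$.}\end{cases} \]
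Put $X=D(n+1)l$. For the rest of the paper $R$ denotes the function
\begin{equation}\label{R}
R(x)=\binom{x}{k}\,\frac{(x+\frac12)_{k'}}{k'!}\,\bigg(\frac{l!}{(x+1)_l}\bigg)^r.
\end{equation}
It lies in ${\mathcal M}_{\mathbb Q}$ by \eqref{contains}. Since $k+k'=rl$, it has the finite value $R(\infty)=l!^r/(k!\,k'!)$ at infinity. This allows us to express $R*y$ using only $l$ powers of $t$, although $R$ has $rl$ zeros.

Let
\[ E(x,z)=\frac{B(x)A(z)-A(x)B(z)}{x-z}, \]
a polynomial over ${\mathbb Z}[1/D]$ of degree less than $n$ in each variable. For $0\leq m<l$ define
\[ \Psi_m(z)=\frac{R(z)}{\rho_m(z)A(z+m)},\qquad P_m(x)=\sum_{j=1}^l\Res_{z=-j}E(x,z+m)\Psi_m(z). \]
Then $P_m\in{\mathbb Q}[x]$ has degree less than $n$. Let $\tilde y=(1/B)*y$, which does not depend on~$l$.

\begin{lemma}\label{pade}
We have
\[ R*y=R(\infty)y+\sum_{m=0}^{l-1}t^{-m}P_m(\vartheta)\tilde y. \]
\end{lemma}

\begin{proof}
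By \eqref{rho},
\[ \frac{1}{x-z}\bigg(\frac{\rho_m(x)}{\rho_m(z)}-\frac{\rho_{m+1}(x)}{\rho_{m+1}(z)}\bigg)=\frac{\rho_m(x)}{B(x+m)}\cdot\frac{E(x+m,z+m)}{\rho_m(z)A(z+m)}. \]
Sum over $0\leq m<l$, multiply by $R(z)$, and add the residues at $z=-1,\dots,-l$. The function $R(z)/\rho_l(z)$ is regular at these points. The residues of $R(z)/(x-z)$ are the principal parts of $R(x)$, whose sum is $R(x)-R(\infty)$. Hence
\[ R(x)=R(\infty)+\sum_{m=0}^{l-1}\frac{P_m(x+m)}{B(x+m)}\,\rho_m(x). \]
Now apply \eqref{shift}.
\end{proof}

For a place $w$ of ${\mathbb Q}$, let $\lVert R\rVert_w$ be the largest $w$-adic absolute value of $R(\infty)$ and of the coefficients of $P_0,\dots,P_{l-1}$.

\begin{lemma}\label{size}
There is a constant $c_1>0$, depending only on $\alpha$, with the following properties. \\
{\bf (a).} We have $\lVert R\rVert_\infty\leq l^{c_1}2^{rl}\binom{k+l}{l}\binom{k'+l}{l}$. \\
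{\bf (b).} We have $\lVert R\rVert_p\leq l^{c_1}$ for all $p$, and $\lVert R\rVert_p\leq 1$ for $p>X$.
\end{lemma}

\begin{proof}
The number $R(\infty)$ is $\binom{rl}{k}$ divided by the multinomial coefficient $(rl)!/l!^r$. The power of $p$ dividing the latter is at most $(rl)^r$, and it is $1$ if $p>rl$. So $R(\infty)$ satisfies all the estimates. Since $E$ is fixed, it remains to estimate the sums
\begin{equation}\label{residues}
\sum_{j=1}^l\Res_{z=-j}(z+m)^a\Psi_m(z),\qquad 0\leq a<n.
\end{equation}

Call a polynomial $(z+\gamma)_b/b!$ a {\it block}. The function $\Psi_m$ is a quotient of products of blocks. Its numerator consists of $\binom{z}{k}$, $(z+\frac12)_{k'}/k'!$, and $n$ copies of $(z+1)_m/m!$. Its denominator consists of $r$ copies of $(z+1)_l/l!$ and, for each $i$, the blocks $(z+\alpha_i)_m/m!$ and $z+m+\alpha_i$.

Put $z=-j+u$. Each linear factor of a block becomes either $u$ or $c(1+u/c)$, where $Dc$ is a nonzero integer of absolute value at most $X$. Therefore
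\[ \Psi_m(-j+u)=\lambda u^{\nu}\prod_c(1+u/c)^{\pm1},\qquad \nu\geq -r, \]
with $O(l)$ factors. Here $\lambda$ is the corresponding quotient of the lowest nonzero coefficients of the blocks, regarded as polynomials in $u$. The first $n$ coefficients of the product over $c$ are $O(l^n)$. Their $p$-adic absolute values are at most $X^n$, and at most $1$ if $p>X$. Thus it is enough to estimate $\lambda$.

At the real place, the lowest coefficients of the first two blocks are bounded by $\binom{k+l}{l}$ and $\binom{k'+l}{l}$. That of $(z+1)_l/l!$ has reciprocal $\pm l\binom{l-1}{j-1}$, which is bounded by $l2^l$. For a nonzero integer $g$ one has $\lvert g\rvert/\lvert g-1+\alpha_i\rvert\leq 1+D/\lvert g\rvert$. The lowest coefficient of $(z+1)_m/(z+\alpha_i)_m$ is therefore bounded by
\[ D\prod_{g=1}^l(1+D/g)^2=O(l^{2D}). \]
Finally, $\lvert m-j+\alpha_i\rvert\geq 1/D$. This proves (a).

Now consider a block $(z+\gamma)_b/b!$ with $\gamma$ $p$-integral. The number of nonzero terms among $\gamma-j,\dots,\gamma-j+b-1$ that are divisible by $p^g$ differs from $\lfloor b/p^g\rfloor$ by at most~$1$, and both numbers vanish if $p^g>X$. So the lowest coefficient of the block has $p$-adic absolute value between $X^{-1}$ and $X$, and it is a unit if $p>X$. If $\gamma$ is not $p$-integral, this absolute value is at least $1$, which suffices for a block in the denominator. This proves (b) except when $p=D=2$, where the numerator contains the block $(z+\frac12)_{k'}/k'!$.

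In that case the poles of $\Psi_m$ other than $-1,\dots,-l$ have $2$-adic absolute value~$2$. So \eqref{residues} is the coefficient of $z^{-1}$ in the Laurent expansion of $(z+m)^a\Psi_m(z)$ on the $2$-adic annulus $1<\lvert z\rvert_2<2$. On the circle $\lvert z\rvert_2=\sigma$ in this annulus we have
\[ \lvert R(z)\rvert_2=\lvert R(\infty)\rvert_2(2/\sigma)^{k'},\qquad \lvert\rho_m(z)A(z+m)\rvert_2\geq 1. \]
Apply Cauchy's inequality and let $\sigma\to 2$. This bounds \eqref{residues} by $2^n\lvert R(\infty)\rvert_2$.
\end{proof}

\begin{proposition}\label{beta}
For each $l$ there is an $a\leq 2n$ such that
\[ \beta_l:=\big(\vartheta^a(R*y)\big)(s) \]
is a nonzero element of $K$. If $v$ is a place of $K$ above the place $w$ of ${\mathbb Q}$, then
\[ \lvert\beta_l\rvert_v\leq c_v\max\{1,\lvert s\rvert_v^{-1}\}^l\,\lVert R\rVert_w\cdot\begin{cases}l^{2n+1}&\text{if $w=\infty$,}\\ 1&\text{otherwise.}\end{cases} \]
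The constants $c_v\geq 1$ are independent of $l$ and equal $1$ for almost all $v$.
\end{proposition}

\begin{proof}
We have
\[ \frac{R(x+1)}{R(x)}=\frac{x+1}{x+1-k}\cdot\frac{x+k'+\frac12}{x+\frac12}\cdot\Big(\frac{x+1}{x+l+1}\Big)^r, \]
so Lemma~\ref{equation} applies with $d=n+r+2\leq 2n+1$. If $\vartheta^a(R*y)$ vanished at $s$ for all $a\leq 2n$, it would vanish there for all $a$, contrary to Lemma~\ref{nonzero}. By Lemma~\ref{pade},
\[ \beta_l=R(\infty)(\vartheta^ay)(s)+\sum_{m=0}^{l-1}s^{-m}\big((\vartheta-m)^aP_m(\vartheta)\tilde y\big)(s). \]
The series $y$ and $\tilde y$ enter only through the finitely many numbers $(\vartheta^iy)(s)$ and $(\vartheta^i\tilde y)(s)$ with $i<3n$. The estimate follows.
\end{proof}

\section{Divisibility of contiguous solutions}

Define step functions on $[0,\infty)$ by
\[ \mu_h(u)=\begin{cases}\chi(\{ru\}>\delta_h)-\sum_{i=1}^n\chi\big(\{u\}\geq 1-\alpha_i^{(h)}\big)&\text{if $D>2$,}\\ \chi(\{ru/2\}>\frac14)+\chi(\{ru/2\}>\frac12)-r\chi(\{u\}>\frac12)&\text{if $D=2$.}\end{cases} \]
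For a prime $p\nmid D$, take $h$ with $hp\equiv 1\pmod D$ and put
\begin{equation}\label{ep}
e_p=\mu_h(l/p),\qquad \alpha_i'=\alpha_i^{(h)}.
\end{equation}
Then $-n\leq e_p\leq 2$, and $e_p=0$ for $p>X$. Note that $p\alpha_i'-\alpha_i\in\{0,1,\dots,p-1\}$.

In this section we prove the following result.
\begin{proposition}\label{divisible}
For each $\epsilon>0$ there is a constant $C$ such that the following holds for all sufficiently large $l$. If $p\geq\epsilon l$ is a prime and $y_i$ is $p$-integral for all $i\leq Cp$, then $p^{-e_p}\beta_l$ is $p$-integral.
\end{proposition}

Fix $\epsilon$, and fix an integer
\[ I\geq n+2+n/\epsilon+2n(1+1/\epsilon). \]
We take $l$ so large that every prime $p\geq\epsilon l$ satisfies $p^2>X$ and $p>D(n+I)$, and that $s$ and $1-s$ are units at all places above $p$. Fix such a prime.

For $0\leq j<p$, let $\Lambda_j$ be the localization of ${\mathbb Z}_p[x]$ at the maximal ideal $(p,x-j)$. We write $f\sim g$ if $f/g$ is a unit of $\Lambda_j$, and we put
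\[ z=\frac{x-j}{p},\qquad b=\Big\lfloor\frac{j+l}{p}\Big\rfloor\leq 1+\frac1\epsilon. \]
For $\gamma\in{\mathbb Z}_p$ we have
\begin{equation}\label{linear}
x+\gamma\sim 1\quad\text{if $p\nmid j+\gamma$},\qquad x+\gamma=p\Big(z+\frac{j+\gamma}{p}\Big)\quad\text{if $p\mid j+\gamma$}.
\end{equation}
The next lemma is a count of the kind made by Dwork \cite[Section~1]{D} and Christol~\cite{C}. Part (a) describes the action of Frobenius on the functions $\rho_m$.

\begin{lemma}\label{local}
{\bf (a).} We have
\[ \frac{\rho_{bp-j}(x)}{\rho_{-j}(x)}\sim\frac{\prod_{i=1}^n(z+\alpha_i')_b}{(z+1)_b^n}. \]
{\bf (b).} There are an integer $\phi\geq e_p$ and a polynomial $M\in{\mathbb Z}_p[z]$ of degree at most $n+2+n/\epsilon$ such that
\[ \frac{R(x)}{\rho_{-j}(x)}\sim p^{\phi}\,\frac{M(z)}{(z+1)_b^r}. \]
\end{lemma}

\begin{proof}
By \eqref{cocycle}, the left-hand side of (a) is $\rho_{bp}(pz)$. The nonunit factors of $(pz+\alpha_i)_{bp}$ are $p(z+\alpha_i'+c)$ for $0\leq c<b$, and those of $(pz+1)_{bp}$ are $p(z+c)$ for $1\leq c\leq b$. The powers of $p$ cancel, which proves (a).

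The left-hand side of (b) is $R(x)\rho_j(pz)$. Apply \eqref{linear} to each of its linear factors. The nonunit factors of $(x+1)_l$ have product $p^b(z+1)_b$, and $(pz+1)_j$ is a unit. The numerator has at most $(k+k')/p+2+n$ nonunit factors. This gives a formula of the stated shape, and it remains to bound $\phi$.

Put $\xi=j/p$, $\kappa=\{k/p\}$, and $\eta=\{l/p\}$. The product $(pz+\alpha_i)_j$ has one nonunit factor if $p\alpha_i'-\alpha_i<j$, that is, if $\alpha_i'<\xi$, and none otherwise. Since $p^2>X$, we have $\ord_p k!=\lfloor k/p\rfloor$, and likewise for $k'!$ and $l!$. Counting powers of $p$ gives
\[ \phi=\sum_{i=1}^n\chi(\alpha_i'<\xi)+\chi(\xi<\kappa)+\tau-r\chi(\xi+\eta\geq 1), \]
where $\tau\geq 0$ is the contribution of $(x+\frac12)_{k'}/k'!$.

Suppose $D>2$. If $\xi+\eta<1$, then $\phi\geq\chi(\kappa>\delta_h)$, because $\kappa>\delta_h$ forces $\xi<\kappa$ or $\xi>\delta_h$. If $\xi+\eta\geq 1$, then
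\[ \phi\geq\sum_{i=1}^n\chi(\alpha_i'<1-\eta)-(n-1)=1-\sum_{i=1}^n\chi(\eta\geq 1-\alpha_i'). \]
In both cases $\phi\geq e_p$.

Suppose $D=2$. Then $k'=k$, and $\tau=1$ when $\xi<\frac12<\xi+\kappa$. If $\xi>\frac12$, then $\phi\geq n-r=2\geq e_p$. If $\xi<\frac12$, then $\xi+\eta\geq 1$ implies $\eta>\frac12$. In addition, at least one of the inequalities $\xi<\kappa$ and $\xi+\kappa>\frac12$ holds when $\kappa>\frac14$, and both hold when $\kappa>\frac12$. So again $\phi\geq e_p$.
\end{proof}

These local formulas can be assembled into a single identity.

\begin{lemma}\label{global}
The function $R$ lies in the ${\mathbb Z}_p[x]$-module
\[ {\mathcal N}=p^{e_p}\sum_{i=0}^I\sum_{m\in{\mathbb Z}}{\mathbb Z}_p[x]\binom{x}{p}^i\rho_m(x). \]
\end{lemma}

\begin{proof}
It suffices to show that $R\in{\mathcal N}_{\mathfrak m}$ for every maximal ideal ${\mathfrak m}$ of ${\mathbb Z}_p[x]$. If $p\notin{\mathfrak m}$, then ${\mathcal N}_{\mathfrak m}$ contains ${\mathcal M}_{{\mathbb Q}_p}$, which contains $R$.

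Suppose that $p\in{\mathfrak m}$ but that ${\mathfrak m}$ contains no $x-j$. Then every $x+\gamma$ with $\gamma\in{\mathbb Z}_p$ is a unit at ${\mathfrak m}$. Up to units, $R$ equals $R(\infty)$ and $\binom{x}{p}$ equals $p^{-1}$. We have $\ord_pR(\infty)\geq -r\geq e_p-I$, so $R\in{\mathcal N}_{\mathfrak m}$.

Suppose finally that ${\mathfrak m}=(p,x-j)$. Since $p>D(b+1)$, the monic polynomials $(z+1)_b^n$ and $\prod_i(z+\alpha_i')_b$ have no common root modulo $p$. So there are $U,V\in{\mathbb Z}_p[z]$ of degree at most $nb$ with
\[ \frac{1}{(z+1)_b^n}=U(z)+V(z)\frac{\prod_{i=1}^n(z+\alpha_i')_b}{(z+1)_b^n}. \]
By Lemma~\ref{local} there are units $u_1,u_2$ of $\Lambda_j$ such that
\[ R=p^{\phi}M(z)(z+1)_b^{n-r}\big(u_1U(z)\rho_{-j}+u_2V(z)\rho_{bp-j}\big). \]
The polynomials in $z$ that multiply $u_1\rho_{-j}$ and $u_2\rho_{bp-j}$ have degree at most $I$. Since $z\sim\binom{x}{p}$ and $\phi\geq e_p$, we get $R\in{\mathcal N}_{\mathfrak m}$.
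\end{proof}

\begin{proof}[Proof of Proposition~\ref{divisible}]
Take $C=I+1$. Let $v$ be a place above $p$, and apply Section~3 over the field $K_v$. For $0\leq i\leq I$ and $m\in{\mathbb Z}$ put
\[ f=\bigg(\binom{x}{p}^i\rho_m\bigg)*y=\binom{\vartheta}{p}^i(t^{-m}y). \]
By Lemma~\ref{global}, it suffices to show that $(\vartheta^af)(s)$ is integral at $v$ for all such $f$ and all $a\geq 0$.

Since $s$ is a unit, the coefficients of $t^{-m}y$ are integral up to order $Cp$. The operator
\[ \binom{\vartheta}{p}=\frac{t^p}{p!}\Big(\frac{d}{dt}\Big)^p \]
takes a series that is integral up to order $c$ to one that is integral up to order $c-p$. So $f$ is integral up to order $p$. As $p>n+I$, the numbers $(\vartheta^af)(s)$ are integral for $a<n+i$.

Now apply Lemma~\ref{equation} to $\binom{x}{p}^i\rho_m$, with $\Lambda={\mathbb Z}_p$, $d=n+i$, and
\[ \tilde A(x)=(x+1)^iA(x+m),\qquad \tilde B(x)=(x+1-p)^iB(x+m). \]
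Since $s$ and $1-s$ are units, $(\vartheta^af)(s)$ is integral for all $a$.
\end{proof}

\section{Proof of Theorem \ref{main}}

We first add up the exponents $e_p$. The functions $\mu_h$ are bounded step functions that vanish near $0$. For fixed $\sigma>0$, the primes $p\leq\sigma l$ contribute $O(\sigma l)$ to $\sum e_p\log p$. The range $\sigma l<p\leq X$ splits into a bounded number of intervals, with endpoints proportional to $l$, on each of which $e_p$ depends only on $p$ modulo $D$. Apply the prime number theorem for arithmetic progressions and let $\sigma\to0$. This gives
\begin{equation}\label{pnt}
\sum_{p\nmid D}e_p\log p=\Omega l+o(l),\qquad \Omega=\bigg\langle\int_0^\infty\mu_h(u)\,\frac{du}{u^2}\bigg\rangle.
\end{equation}

If $D>2$, then \eqref{G} and the relation $1-\alpha_i^{(h)}=\alpha_i^{(-h)}$ show that
\[ \Omega=(n-1)\langle G(\delta_h)\rangle-\sum_{i=1}^n\big\langle G(\alpha_i^{(h)})\big\rangle. \]
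If $D=2$, the values $G(\frac12)=2\log 2$ and $G(\frac14)=\frac{\pi}{2}+3\log 2$ give
\[ \Omega=\frac{r}{2}\big(G(\tfrac14)+G(\tfrac12)\big)-rG(\tfrac12)=(n-2)\Big(\frac{\pi}{4}+\frac{\log 2}{2}\Big). \]
The product of binomial coefficients in Lemma~\ref{size}(a) is at most $(en)^l$ if $D>2$ and at most $(en/2)^{2l}$ if $D=2$. Comparing with \eqref{H1} and \eqref{H2}, we find in both cases that
\begin{equation}\label{arch}
\log\lVert R\rVert_\infty\leq\big(\Omega-H(\alpha)\big)l+O(\log l).
\end{equation}

Put
\[ \epsilon=\frac{H(\alpha)-\hgt(s)}{2(c_1+n)}>0, \]
and let $C$ be the constant of Proposition~\ref{divisible}. Let ${\mathcal P}$ be the set of primes in Theorem~\ref{main} for this $C$. For large even $l$, let ${\mathcal G}$ be the set of primes in $[\epsilon l,X]$ that are not in ${\mathcal P}$, and let $T$ be the number of primes $p\leq X$ that are not in ${\mathcal G}$.

Apply the product formula to $\beta_l\neq 0$. At the places above ${\mathcal G}$ we use Proposition~\ref{divisible}. At all other places we use Proposition~\ref{beta}, together with Lemma~\ref{size}(b) at the finite ones. The result is
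\begin{equation}\label{product}
0\leq-\sum_{p\in{\mathcal G}}e_p\log p+l\hgt(s)+\log\lVert R\rVert_\infty+c_1T\log X+O(\log l).
\end{equation}
Since $\lvert e_p\rvert\leq n$, and $e_p=0$ for $p>X$, Equation \eqref{pnt} gives
\[ \sum_{p\in{\mathcal G}}e_p\log p\geq\Omega l-nT\log X+o(l). \]
Substituting this and \eqref{arch} into \eqref{product}, we obtain
\[ \big(H(\alpha)-\hgt(s)\big)l\leq(c_1+n)T\log X+o(l), \]
that is, $T\geq(2\epsilon+o(1))\,l/\log X$. There are only $(\epsilon+o(1))\,l/\log X$ primes below $\epsilon l$. Hence
\[ \#\{p\in{\mathcal P}\mid p\leq X\}\geq\bigg(\frac{\epsilon}{D(n+1)}+o(1)\bigg)\frac{X}{\log X}. \]
This holds as $X=D(n+1)l$ runs through all large multiples of $2D(n+1)$, so ${\mathcal P}$ has positive lower density. This proves Theorem~\ref{main}.

\section{Examples}

Suppose that \eqref{ode} is of Calabi-Yau type, and let $N$ be the largest denominator of the $\alpha_i$. Then $\delta_h=1/N$ for all $h$. For $N\geq 3$, Equation \eqref{H1} becomes
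\begin{equation}\label{HCY}
H(\alpha)=(n-1)\big(G(1/N)-\log 2\big)-\sum_{i=1}^nG(\alpha_i)-\log(en).
\end{equation}
By \eqref{G} we have $G(1/N)=N-\sum_{i\geq 1}1/\big(i(iN+1)\big)$, so
\begin{equation}\label{GN}
N-\frac{\pi^2}{6N}<G(1/N)<N.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{CY}]
For $N=2$ the inequality follows from \eqref{H2}, since $0.43<\frac{\pi}{4}-\frac12\log 2<0.44$. Let $N\geq 3$. The sequence $\alpha$ is stable under $x\mapsto 1-x$ and lies in $[1/N,1-1/N]$. Since $G$ is convex,
\[ \sum_{i=1}^nG(\alpha_i)\leq\frac{n}{2}\big(G(1/N)+G(1-1/N)\big). \]
We also have $G(x)-G(1-x)=\pi\cot\pi x$. So \eqref{HCY} and \eqref{GN} give
\[ H(\alpha)\geq nN\bigg(\frac{\pi}{2N}\cot\frac{\pi}{N}-\frac{\log 2}{N}\bigg)-N-\log(en). \]
The expression in parentheses increases with $N$ and exceeds $0.07>1/15$ at $N=3$. This proves the inequality, and shows that $H(\alpha)\to\infty$ as $n\to\infty$.

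For each $n$ there are only finitely many $\alpha$ of Calabi-Yau type, because every denominator $d$ that occurs satisfies $\varphi(d)\leq n$. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Dwork}]
Here $n=N-1$, and the multiplication formula for the gamma function gives $\sum_{i=1}^{N-1}G(i/N)=N\log N$. By \eqref{HCY} and \eqref{GN},
\begin{align*}
H(\alpha)&>(N-2)(N-\log 2)-\frac{\pi^2}{6}-N\log N-\log(eN)\\
&>N(N-\log N-4).
\end{align*}
The point $s=\psi_0^{-N}$ has height $N\hgt(\psi_0)$, so Theorem~\ref{main} applies to it. For almost all $p$, each of $t-s$ and $\psi-\psi_0$ is a power series in the other with $p$-integral coefficients and no constant term. For such $p$, integrality up to a given order is the same in the two variables.
\end{proof}

For small $N$ it is better to use \eqref{HCY} directly. For the Dwork family it gives the following lower bounds.
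\[ \begin{array}{c|ccccc} N&5&6&7&8&10\\ \hline H(\alpha)&1.62&6.88&14.05&23.12&47.00\end{array} \]
For example, let $s=a/b\neq 0,1$ be a rational number. Theorem~\ref{main} applies to the quintic family when $\lvert a\rvert,\lvert b\rvert\leq 5$, to the family of degree $7$ when $\lvert a\rvert,\lvert b\rvert\leq 10^6$, and to the family of degree $10$ when $\lvert a\rvert,\lvert b\rvert\leq 10^{20}$.

\end{document}
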